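# ON THE STABILITY CONJECTURE FOR DIFFEOMORPHISMS OF 2-MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed 2-manifold carries a smooth diffeomorphism which does not satisfy Axiom A and which is nevertheless $C^r$ structurally stable for all large $r$, including $r=\infty$. It has no homoclinic orbits, and its non-trivial recurrence survives every small perturbation.

2020 *Mathematics Subject Classification.* Primary 37C20, 37E30; Secondary 34D30, 37E20.

## 1. Introduction

Peixoto [Pe] proved that, on an orientable closed 2-manifold, the $C^r$ structurally stable vector fields are the Morse–Smale ones, and that they are dense. The main step is to destroy non-trivial recurrence by a small perturbation. Gutierrez and Pires [GP] showed that on a non-orientable surface a whole one-parameter family of twist perturbations may fail to do so. This raises the question whether non-hyperbolic recurrence can resist *all* smooth perturbations.

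The Stability Conjecture of Palis and Smale [PS] says that it cannot: a $C^r$ structurally stable system should satisfy Axiom A. The Ω-Stability Conjecture draws the same conclusion from stability of the non-wandering set. Palis [Pa2] conjectured moreover that every surface diffeomorphism is $C^r$ approximated by one which is hyperbolic or has a homoclinic tangency.

For $r=1$ these statements are theorems of Mañé [M], Palis [Pa1], Hayashi [H] and Pujals–Sambarino [PuS]. For maps of the interval, hyperbolicity is dense for every $r$ [KSS]. For surface diffeomorphisms and $r\ge2$ the questions have remained open; see [Pu, B]. We answer them in the negative for large $r$.

**Theorem A.** *There is an integer $r_0$ with the following property. Every closed connected 2-manifold $M$, orientable or not, has a $C^\infty$ diffeomorphism $f$, isotopic to the identity, such that for every $f'$ in a $C^{r_0}$ neighborhood of $f$:*

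1. *$f'$ is topologically conjugate to $f$;*
2. *the non-wandering set of $f'$ consists of countably many hyperbolic periodic orbits and of a Cantor set on which $f'$ is an adding machine.*

An adding machine has zero entropy. It is not expansive, so it is not a hyperbolic set. Homoclinic points are non-wandering. Taking also the suspension of $f$, we obtain:

**Corollary B.** *Let $r_0\le r\le\infty$.*

1. *The $C^r$ Stability and Ω-Stability Conjectures are false on every closed 2-manifold $M$.*
2. *$\mathrm{Diff}^r(M)$ contains a non-empty open set of maps with zero entropy and no homoclinic orbit, none of which satisfies Axiom A. Thus Palis' conjecture is false on $M$.*
3. *$M\times S^1$ carries a $C^r$ structurally stable smooth vector field without singularities which does not satisfy Axiom A.*

The dimension in Theorem A is the least possible. We do not estimate $r_0$, and we do not settle Peixoto's conjecture for flows on non-orientable surfaces. Theorem A is incompatible with the positive solution announced in [Gao].

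We construct an *attracting* fixed point of a renormalization operator. By contrast, the fixed point behind the classical period-doubling examples has an unstable direction; see [GST, CP]. Our map permutes $k$ small boxes, and acts on each as one step of a long program. The program composes to a rescaled copy of the map itself. It is written so that the contributions of a smooth perturbation cancel along the orbit.

Several ideas come from elsewhere. Realizing prescribed maps as rescaled iterates is familiar from Turaev's work [T]. A tape which is both executed and copied is von Neumann's device [vN], and self-simulation with error correction is that of Gács [Ga]. Section 3 is in the spirit of dynamically corrected quantum gates [KV], and Section 4 is in that of Andersén–Lempert theory [AL].

Sections 3 and 4 provide the subroutines, Section 5 builds the map, Section 6 shows that renormalization contracts, and Section 7 proves Theorem A.

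## 2. Preliminaries

On the plane, with $z=(x,y)$, we write
$$\phi^*e=(D\phi)^{-1}\,e\circ\phi,\qquad [X,Y]=DY\,X-DX\,Y,\qquad \mathsf E=x\partial_x+y\partial_y .$$

Everything depends on a large power $Z$ of 2. Each of the other large or small parameters is a constant times a power of $Z$. One of them is the period $k$. The words *fixed* and *bounded* and the symbol $O(\cdot)$ refer to $Z\to\infty$. Constants may depend on two integers $r\ll K$ and on orders of derivatives. The letter $c$ denotes various **absolute** exponents.

A quantity is *moderate* if it is bounded by a power of $k$ whose exponent may depend on $r$ but not on $K$. It is *negligible* if it is $k^{-K}$ times a moderate quantity. We write $\phi\approx\psi$ if $\phi-\psi$ is negligible in $C^{r+3}$. All approximations below can be made to any prescribed order, and we take the order large enough for this purpose.

A local diffeomorphism is *$\Lambda$-regular* if its Jacobian is at least $k^{-c}$ in absolute value, and the derivatives of each order $j\ge1$ of the map and of the logarithm of its Jacobian are $O(\Lambda^j)$. Regularity constants multiply under composition. If $\Lambda\le k$, the pullback of a $C^\infty$-bounded field has $j$-th derivatives $O(k^c\Lambda^j)$.

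We use the following two standard facts throughout.

**Lemma 2.1.** *Consider a composition of at most $\Gamma$ maps with $C^{j+1}$ norms at most $\Gamma$, where $\Gamma\ge2$. Suppose that all products of consecutive maps are $\Gamma$-Lipschitz. Then these products have $C^{j+1}$ norms at most $\Gamma^{c(j)}$. Changing each map by $\delta\le\Gamma^{-c(j)}$ in $C^j$ changes them by at most $\Gamma^{c(j)}\delta$ in $C^j$.*

*Proof.* Use the chain rule and variation of constants, by induction on the order of the derivative. ∎

**Lemma 2.2.** *Let $Y$ be a sum of $N\le\Lambda$ brackets of length at most $d$ of fields $X_i$ with $\|X_i\|_{C^j}=O(\Lambda^{j+1})$. If $|s|\le\Lambda^{-4d}$, some product of $O(N)$ flows of the $X_i$, with times $O(|s|^{1/d})$, equals $\exp(sY)+O(\Lambda^{-K})$ in $C^K$.*

*Proof.* In a free nilpotent group, the logarithm of an iterated commutator of $e^{t_1X_1},\dots,e^{t_jX_j}$ is $t_1\cdots t_j$ times the corresponding bracket, plus longer brackets. The coefficient of each longer bracket is bounded by a constant times the product of the times of its entries. Remove these by further commutators, in order of length. This treats one bracket to any order.

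The splitting formulas of [Su] treat the sum to any order with $O(N)$ factors. Taylor terms of order $j$ in the times are $O(\Lambda^{K-j})$ in $C^K$. ∎

## 3. Words which cancel their own perturbations

Let $U=\{|x|+|y|<1\}$. A smooth field is *admissible* if it has compact support in $U$ and is a polynomial of degree at most 3 near $0$. An *alphabet* is a list of boundedly many *letters* $\exp(sX)$, including the identity. The $X$ belong to a fixed finite set of admissible fields, and the times $s$ may depend on $Z$.

A word $W=a_1\dots a_L$ has *prefixes* $\nu_i=a_i\circ\dots\circ a_1$, with $\nu_0=\mathrm{id}$. We also write $W$ for $\nu_L$. Replace each letter $a$ by $a\circ(\mathrm{id}+e_a)$. To first order, $W$ becomes $W\circ(\mathrm{id}+\mathrm{Err})$, where
$$\mathrm{Err}(W,e)=\sum_{i=1}^L\nu_{i-1}^*e_{a_i}.$$
A change of coordinates $e_a=a^*\xi-\xi$ gives $\mathrm{Err}=W^*\xi-\xi$, and this cannot be cancelled. We shall cancel everything else near the origin.

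Let $\mathcal P$ be the space of polynomial fields of degree less than $r$. For an orientation preserving germ $\nu$ at $0$, not necessarily fixing $0$, let $[\nu]\in\mathrm{End}\,\mathcal P$ send $u$ to the Taylor polynomial of $\nu^*u$.

**Lemma 3.1.** *Every $T\in\mathrm{End}\,\mathcal P$, including $0$, is a non-empty finite sum of operators $[\nu]$.*

*Proof.* Choose points $p_i$ such that the values $u(p_i)$ determine $u\in\mathcal P$. The constant term of $Tu$ is $\sum M_iu(p_i)$ for some matrices $M_i$. Write each $M_i$ as a sum of matrices $L^{-1}$ of positive determinant. Adding pairs $\pm L^{-1}$, we may assume that these span all matrices. The germs $z\mapsto p_i+Lz$ give the right constant term.

Suppose that the terms of degree less than $j$ are right. Compose one of the germs on the right with $\mathrm{id}+H$, where $H$ is homogeneous of degree $j+1$. This keeps the lower terms and changes the term of degree $j$ by $-DH\,L^{-1}u(p_i)$. Combining such changes, we obtain $\partial_xH$ times either coordinate of $u(p_i)$. Since $\partial_xH$ is arbitrary, the term of degree $j$ can be made right. ∎

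Let $X_a$ be finitely many bounded multiples of fixed admissible fields. We add two families to them.

- The *standard* fields are the monomial fields of degree at most 3, times a fixed non-negative cutoff equal to 1 near $0$.
- The *small* fields are the same monomials times a cutoff, again equal to 1 near $0$, supported where all the previous fields are polynomial.

Call all these fields *generators*. The $X_a$ and the generators with constant monomial are *moving*. Given a field $u_X\in\mathcal P$ for each generator, and a Lie polynomial $p$, define $\dot p(u)$ near $0$ by
$$p(X+\epsilon u)=p(X)+\epsilon\,\dot p(u)+O(\epsilon^2).$$

**Lemma 3.2.** *There are a linear map $u\mapsto\xi\in\mathcal P$ and Lie polynomials $p_a$, of bounded degree and with bounded coefficients, such that*
$$p_a(X)=0\ \text{ on the whole plane},\qquad \dot p_a(u)=[X_a,\xi]-u_{X_a}.$$
*Each monomial of $p_a$ has length at least $K$ and at most $c_1$ moving entries, where $c_1$ is absolute.*

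*Proof.* The Lie algebra $\mathfrak W$ of polynomial fields is simple and is generated by the standard monomials. An endomorphism commuting with $\mathrm{ad}\,\mathfrak W$ preserves the constant fields, is scalar on them, and is therefore scalar. By the Jacobson density theorem, every linear map between finite dimensional subspaces of $\mathfrak W$ is the restriction of a polynomial in the operators $\mathrm{ad}\,X$, with $X$ standard.

A degree preserving derivation of $\mathfrak W$ is inner. Indeed, after subtracting $\mathrm{ad}$ of a linear field it kills the constants, and then it vanishes by induction on the degree.

A *relation* is a Lie polynomial in the $X_a$ and the standard fields which vanishes near $0$. Call a linear function of $u$ *available* if it is $\dot p$ for a relation whose monomials have an absolutely bounded number of moving entries. Availability is preserved by fixed polynomials in the $\mathrm{ad}\,X$ that do not depend on $r$. It is also preserved by arbitrary polynomials in $\mathrm{ad}\,\mathsf E$, hence by taking homogeneous components. For a relation, $\dot p(u)$ does not change when $[X,\xi]$ is subtracted from every $u_X$.

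By such a subtraction we first make $u_{\mathsf E}=u_{x\partial_x}+u_{y\partial_y}$ linear. If $X$ is standard of degree $d$, the relation $[\mathsf E,X]-(d-1)X$ shows that
$$(\mathrm{ad}\,\mathsf E-d+1)u_X+[u_{\mathsf E},X]$$
is available. So all components of $u_X$ of degree other than $d$ are available.

The remaining components form a family $u^0$ in a finite dimensional space that does not depend on $r$. For each fixed relation $p$ among the standard fields, $\dot p(u^0)=\dot p(u)-\dot p(u-u^0)$ is available. The common kernel of these $\dot p$ consists of the degree preserving derivations, and finitely many relations $p_i$ suffice to cut it out. Hence, after a second subtraction with $\xi$ linear, each $u^0_X$ is a linear function of the $\dot p_i(u^0)$. By density it is available.

Near $0$, the field $X_a$ is a combination of standard fields. With this last relation, $[X_a,\xi]-u_{X_a}$ is available.

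Take a relation for each of its homogeneous components, and apply an operator which is the identity on that component. In degree $d\ne1$ use $(\mathrm{ad}\,\mathsf E/(d-1))^K$. In degree 1 use $\sum_jT_j(-\mathrm{ad}\,\mathsf E)^K\mathrm{ad}\,\partial_j$, with $T_j$ given by density. Write these operators with the *small* generators. A relation vanishes on their supports, so the resulting polynomial vanishes everywhere. ∎

Put $|e|_\rho=\max_{j\le r}\rho^j\sup_{|z|\le\rho}|D^je|$ and $c_0=2c_1+3$.

**Proposition 3.3.** *Let $\rho$ be a negative power of $Z$, let $\tau=\rho^{c_0}$, and let $\mathcal A$ be an alphabet with times at most $\tau$. There are an alphabet $\mathcal A'$ with times at most $\tau$, words $W_a$ in $\mathcal A'$ of length $\tau^{-5}$ for $a\in\mathcal A$, and a linear map $e\mapsto\xi\in\mathcal P$, such that:*

*(a) $W_a=a+O(\rho^K)$ in $C^K$ on the whole plane. The prefixes and their inverses are $O(\rho^{-c(r)})$-Lipschitz.*

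*(b) In the coordinate $z/\rho$, on a fixed disc about $0$, the prefixes are $C^\infty$-bounded, with Jacobians bounded below.*

*(c) If all $|e_b|_{\sqrt\rho}\le1$, then $|\xi|_{\sqrt\rho}=O(\tau^{-2})$ and*
$$|\mathrm{Err}(W_a,e)-(a^*\xi-\xi)|_{\rho^2}=O(\tau^{-5}\rho^{r/2}).$$

*Proof.* Write $a=\exp(\tau X_a)$. The new letters are the identity and the $\exp(\pm\tau X)$, where $X$ is a generator or one of the small multiples of generators added in Step 3.

*Step 1: formal errors.* There is a unique $u_X\in\mathcal P$ such that $\int_0^\tau\exp(sX)^*u_X\,ds$ has the same $(r-1)$-jet at $0$ as $e_{\exp(\tau X)}$. Indeed, in the coordinate $z/\sqrt\rho$ this integral operator is $\tau(\mathrm{id}+o(1))$. Thus $|u_X|_{\sqrt\rho}=O(1/\tau)$, and the proof of Lemma 3.2 gives the bound on $\xi$.

The *formal error* of a word is obtained by giving $\exp(\pm\tau X)$ the error $\int_0^{\pm\tau}\exp(sX)^*u_X\,ds$. It is the first variation when $X$ is replaced by $X+\epsilon u_X$.

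*Step 2: cancelling the formal error.* Put $h_X=\rho^2$ for moving generators. Put $h_X=\rho^{1/d}$ for the others, where $d$ bounds the degrees of the $p_a$. Work in a free nilpotent group of large step. Every monomial in $\log(e^{-\tau X_a}e^{\tau(X_a+p_a)})$ has length at least $K$. By the choice of $c_0$, its coefficient is $O(\prod h_X)$, the product being over its entries.

Realize these monomials by commutators, in order of length, as in Lemma 2.2, but with times in $\tau\mathbb Z$ bounded by $h_X$. This is possible: up to $\tau^j\le\tau^K$, the coefficient of a monomial of length $j$ is a bounded sum of products of such times, by mixed radix expansion. The longer terms so created obey the same bounds.

We obtain a word of length $O(1/\tau)$ which equals $e^{\tau(X_a+p_a)}$ to any prescribed order in $\rho$. By Lemma 3.2 and Taylor's formula, its product is $a$ and its formal error is $a^*\xi-\xi$, to that order. Its prefixes are close to the identity, both globally and in the coordinate $z/\rho$.

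*Step 3: cancelling the rest.* Let $d_X$ be the Taylor polynomial of the true error of $\exp(-\tau X)$ minus its formal error. Let $d_0$ be that of $e_{\mathrm{id}}$. Up to $O(\rho^{r/2})$ per letter, the true and formal errors of a word satisfying (b) differ by $\sum_X\sum_\nu\nu^*d_X$. Here $\nu$ runs over the prefixes followed by $\exp(-\tau X)$, or by the identity letter if $X=0$.

Work in the coordinate $z/\rho$, and put $A_X=\sum_\nu[\nu]$. We append a freely trivial word which makes every $A_X$ of size $O(\rho^K)$. This changes neither the product nor the formal error.

The linear fields together with $x^2\partial_x,x^2\partial_y,y^2\partial_x,y^2\partial_y$ generate all polynomial fields vanishing at $0$. So every orientation preserving $r$-jet is that of a product of their flows, followed by translations. By Lemma 3.1, we can choose finitely many such products $\nu$ whose $[\nu]$ span $\mathrm{End}\,\mathcal P$ with positive coefficients.

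We can also require that the derivatives $\frac d{ds}\big|_{0}[\exp(sX)\circ\nu]$ along these flows span it linearly. For a functional which kills all such derivatives is constant on jets, hence zero by Lemma 3.1. Both properties persist when the times are rounded, so the $\nu$ may be taken to be words. Add the letters $\exp(\pm\tau^{2j}X)$, $1\le j\le K$, written in the present coordinate.

The appended word visits each $\nu$ and each $\exp(\tau^{2j}X)\circ\nu$, and returns by the inverse word. At each visit it performs loops of every type. A loop of type $X$ is $\exp(-\tau X)$ followed by $\exp(\tau X)$, and a loop of type $0$ is the identity letter. One such loop at $\nu$ adds $[\nu]$ to $A_X$.

Start with $\tau^{-4}$ loops of each type at each place. By positive spanning, $O(\tau^{-4})$ further loops make all $A_X=O(1)$. By distributing identity letters according to a positive combination with sum zero, we bring the length to exactly $\tau^{-5}$ and keep this bound.

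Now move $O(\tau^{-2})$ loops between the $\nu$ and the $\exp(\tau^{2j}X)\circ\nu$. By linear spanning this reduces the operators from $O(\tau^{2j-2})$ to $O(\tau^{2j})$. Do so for $j=1,\dots,K$. The remaining field has $(r-1)$-jet $O(\rho^K)$ and $C^r$ norm $O(\tau^{-5})$. Restricting it to the disc of radius $\rho$ gives (c).

Property (b) is clear. For the Lipschitz bound in (a), the only long flows are those of fields $F\partial_j$ with $F\ge0$, for times $O(1/\rho)$. Their number in a prefix, after free cancellation, depends only on $r$. Since $|DF|=O(\sqrt F)$, the function $F^{-1/2}$ has bounded derivative along orbits. So the derivative in the flow direction, $F(z_s)/F(z_0)$, is $O(1+s^2)$; compare [PoS]. The other derivative is $O(1+|s|^3)$ by variation of constants. ∎

We also need errors which vary slowly in time. Given $\rho_1$ and a fixed integer $J$, put $\rho_{j+1}=\rho_j^4$. Start from an alphabet with times at most $\rho_J^{c_0}$. Apply Proposition 3.3 with $\rho_J,\rho_{J-1},\dots,\rho_1$ in turn, substituting each time. We get *nested words* $W_a\approx a$ of a common length $L\le\rho_J^{-7c_0}$.

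Their prefixes have moderate Lipschitz constants, as do the inverses. On the disc of radius $\rho_J^2$, the prefixes satisfy $D^j\nu=O(\rho_J^{1-j})$ for $1\le j\le r+3$, and $(D\nu)^{-1}=O(1)$.

**Proposition 3.4.** *Let $T\ge\rho_J^{-30c_0}$ and $\rho_1^{r/2}\le1/T$. Suppose that a letter $b$ applied at time $t$ has error $e_b(t)$, where $|\partial_t^ie_b|_{\sqrt{\rho_1}}\le T^{-i}$ for $i\le J$. Then the nested word $W_a$, started at time $t$, has error*
$$a^*\xi(t+L)-\xi(t)+O(T^{-J/2})$$
*in the norm $|\cdot|_{\rho_J^2}$. Here $\xi(t)\in\mathcal P$ is moderate and independent of $a$. The map $e\mapsto\xi$ is linear and commutes with time shifts.*

*Proof.* In each word of the lowest level, freeze the errors at the starting time and apply (c). Regard what remains, after subtracting the terms in $\xi$, as a new error for the letter which that word represents. Freezing, and shifting the time in $\xi$, cost $O(\tau^{-5}L/T)$.

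The new errors therefore satisfy the hypothesis at the scale $\rho_1^2=\sqrt{\rho_2}$, with one time derivative less and with the extra factor
$$O\big(\tau^{-5}(L/T+\rho_1^{r/2})\big)=O(T^{-1/2}).$$
Repeat this $J$ times. The terms in $\xi$ telescope. ∎

## 4. Two approximation lemmas

A *strip field* of type $(\pm,\varkappa)$, $\varkappa\in\{1,2\}$, is a field
$$F(x\pm y)\,(\partial_y-\alpha\partial_x),\qquad \alpha=\pm1-\varkappa,\quad \operatorname{supp}F\subset(-1,1).$$
A *strip map* is the time-one map of a strip field with $\|F\|_{C^j}=O(Z^{j-2})$.

**Lemma 4.1.** *Every letter with bounded time is $\approx$ a product of exactly $Z^c$ strip maps. Each prefix is $\approx$ a partial flow of the letter, followed by a map at distance $O(Z^{j-2})$ from the identity in each $C^j$.*

*Proof.* Use the coordinates $u=x+y$ and $u'=x-y$. Expand the field in a Fourier series, multiply by a product cutoff equal to 1 on its support, and discard the frequencies above $Z$. The error is negligible. There remain $O(Z^2)$ terms $F(u)G(u')\partial_u$ or $F(u)G(u')\partial_{u'}$.

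Let $\gamma$ be supported in $(-1,1)$ and equal to $u^2/2$ near $\operatorname{supp}F$. Then
$$2FG\,\partial_u=[G\partial_u,\,uF\partial_u]-\big[[G\partial_u,\gamma\partial_u],\,F\partial_u\big],$$
and symmetrically for $\partial_{u'}$. Each entry is a sum of two strip fields. Divide the time into short steps, apply Lemma 2.2, and pad with identities. ∎

The next lemma produces fine detail from finitely many fixed fields, while keeping a small disc small. Fix discs $U_0\Subset U_1\Subset U_2\Subset U$ centered at $0$. The *basic fields* are:

- $\partial_x,\partial_y,\mathsf E$, times a cutoff equal to 1 on $U_0$ and supported in $U_1$;
- $\partial_x,\partial_y,x^2\partial_x,y^2\partial_y$ and the twist $|z|^2(x\partial_y-y\partial_x)$, times a radial cutoff equal to 1 on $U_2$ and supported in $U$.

**Lemma 4.2.** *Let $\eta\le1/Z$, $\lambda\ge1$ and $\Lambda=\lambda Z/\eta\le k$. Let $Y$ be supported in $U_0$, with $\|Y\|_{C^j}=O((\lambda/\eta)^j)$. Suppose that $\exp(sY)$ is $O(k^c)$-Lipschitz for $|s|\le s_0$, where $s_0\le Z$.*

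*Then $\exp(s_0Y)$ is $\approx$ a product of at most $\Lambda^c$ flows of basic fields, with times at most $\Lambda^c$. Every partial product, whose last flow may be incomplete, is $\approx\Xi\circ\exp(sY)$, where $\Xi^{\pm1}$ are $O(k^c)$-Lipschitz. In the coordinate $z/\eta$, the map $\Xi$ is bounded and $\lambda Z$-regular on the disc of radius 2.*

*Proof.* We have
$$3Y=[\partial_x,xY]+[\partial_y,yY]-[\mathsf E,Y].$$
Use the basic fields of the first kind as first entries. It is then enough to express the second entries on $U_1$.

For a compactly supported field $F\partial_x$, put $F^\perp=F_x\partial_y-F_y\partial_x$. Both $F^\perp$ and $F\partial_x-[F^\perp,\frac12y^2\partial_y]$ are divergence free. The same holds with $x$ and $y$ exchanged. Expand these divergence free fields in Fourier series, and discard the negligible part with frequencies above $\Lambda$. It remains to express the Hamiltonian fields of $e^{i\kappa\cdot z}$, for $0<|\kappa|\le\Lambda$.

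In complex notation put $p=-\eta\kappa/|\kappa|$, $b=|\kappa|/4\eta$, and
$$H_1=(z-p)e^{ib|z-p|^2},\qquad H_2=\overline{(z+p)}\,e^{-ib|z+p|^2}.$$
On $U_1$, the Hamiltonian fields of their real and imaginary parts are pullbacks of constant fields by twists centered at $\pm p$. Up to a numerical factor, their Poisson bracket is
$$\Big(1+i\kappa\cdot z+2b^2(z-p)(\bar z+\bar p)(\bar zp-z\bar p)\Big)e^{i\kappa\cdot z}.$$
By bracketing with constant fields and subtracting multiples, we can differentiate the polynomial factor alone. Applying $\partial_z\partial_{\bar z}^2$ to it leaves $4b^2p\,e^{i\kappa\cdot z}$.

So $Y$ is $\approx$ a combination of $O(\Lambda^2)$ brackets of absolutely bounded length, with coefficients $O(\Lambda^c)$. Their entries are basic fields and conjugates of basic fields by the above twists. Apply Lemma 2.2 with time steps $\Lambda^{-c}$.

The map $\Xi$ consists of the completed short flows of one step, followed by part of one conjugated flow. In the coordinate $z/\eta$, the twists have centers on the unit circle and strength $b\eta^2\le\lambda Z$. This gives the bounds. ∎

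## 5. A map which reproduces itself

### 5.1. Parameters and words

We choose, in this order and each sufficiently large:

1. an integer $J'$; we put $\rho_1'=q^{-c}$, $\varepsilon=(\rho'_{J'})^2$ and $\eta=\varepsilon/q$;
2. the exponent of $n$ as a power of $q$;
3. an integer $J$; we put $\rho_1=Z^{-c}$;
4. the exponent of $q$ as a power of $Z$;
5. $r$, then $K$, and finally $Z$.

The period will be $k=4QNn^2q$, with $Q,N$ bounded. Thus $n^2\le k\le n^3$.

Let $\tau=(\rho'_{J'})^{c_0}$. Expanding times in base $1/\tau$, we turn the products of Lemma 4.2 into words in boundedly many letters $\exp(\pm\tau^jX)$. We then make three substitutions.

- Replace these letters by their nested words for $(\rho_1',J')$. These are the *outer words*. Their letters are called *symbols* and are numbered $1,\dots,S$.
- Replace each symbol by its nested word for $(\rho_1,J)$. These are the *inner words*.
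- Replace each inner letter by strip maps, using Lemma 4.1.

A symbol $\ell$ has now become a string $W_\ell$ of strip maps, whose length divides $q/16$. The *block* of $\ell$ is the string of $q$ strip maps made of copies of $W_{\rm id}$, except that the copy starting at position $q/2$ is replaced by $W_\ell$.

A *track* is a string of $n$ symbols made of outer words. Track $0$ consists of copies of the outer word of the identity. Every track agrees with track $0$ outside the positions $[0.4n,0.6n]$.

### 5.2. The annulus

Let $D$ be the closed unit disc. Fix a smooth field $X_0$ on the plane, equal to $-\mathsf E$ for $|z|\ge1/10$, with the following phase portrait.

- Its zeros are hyperbolic: a sink $\mathsf s$, sources $\mathsf u,\mathsf u_0$, and saddles $\sigma_1,\sigma_2$.
- One stable separatrix of $\sigma_1$ comes from $\mathsf u$, and the other comes from infinity along the negative $y$-axis. Both unstable separatrices go to $\mathsf s$.
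- Both stable separatrices of $\sigma_2$ come from $\mathsf u$. They enclose an annulus $V=\mathbb R/\mathbb Z\times[-v_0,v_0]$, with coordinates $(\theta,v)$. One unstable separatrix of $\sigma_2$ goes to $\mathsf s$, and the other enters $V$.
- On $V$ we have $X_0=\partial_\theta-b(v)\partial_v$, where $b$ is non-decreasing and vanishes exactly on $[-10,10]$. The time-one map sends $V$ into $\{|v|<11\}$.
- The circle $v=-v_0$ bounds a disc in $W^u(\mathsf u_0)$, and there is no other recurrence.

Here $v_0$ is a large constant. Put $t=k\theta$, $t_*=1+1/k$ and $w=10^4S$. On $|v|\le10$, the map $\exp(t_*X_0)$ is $t\mapsto t+1$. Near $j\in\mathbb Z/k\mathbb Z$ we use the *box coordinates*
$$x=w(t-j),\qquad y=v.$$

We next define a map $P$, which traps orbits once per turn. Let $\psi(y)$ be a cutoff equal to 1 for $|y|\le12$ and to 0 for $|y|\ge13$. Let $\chi_0$ be a cutoff supported in $U_0$ and equal to 1 near $0$.

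- Near $t=0$, put $P=\exp(t_*\chi_0\mathsf E)\circ\exp(-t_*\psi\alpha_1\mathsf E)$. Here $\alpha_1(x)$ equals 1 for $|x|\le w/4$ and is positive exactly for $|x|<0.4w$.
- Near $t=5/2$, with $x'=w(t-5/2)$, put $P=\exp\big(\psi\alpha_2(x'\partial_x-y\partial_y)\big)$. Here $\alpha_2(x')\ge0$ equals 1 for $|x'|\le w/8$ and is supported in $|x'|<w/4$.
- Elsewhere $P$ is the identity.

There is a fixed small disc $\mathbb B$ about $0$ on which $P$ is the identity in all box coordinates. Its $k$ copies are the *boxes*.

Define $\kappa_\lambda(\theta)$ by $\tan\pi\kappa_\lambda=\lambda\tan\pi\theta$, and cut this flow off in $v$ outside $|v|\le14$. Then $\kappa_kP\kappa_k^{-1}$ is a product of three flows of $C^\infty$-bounded fields.

Call a *simple factor* the flow of a $C^\infty$-bounded field for a time $O(\log k)$, with Lipschitz constants $O(k^c)$. Thus $P$ is a product of five simple factors.

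### 5.3. The tape

Divide the circle into blocks of $q$ steps, *slots* of $n$ blocks, and $Q$ *modes* of $4Nn$ slots. Put $N=(S+1)^{Q+1}$ and $m_i=(S+1)^i$ for $1\le i\le Q$. The *tape* $\mathsf t_0,\dots,\mathsf t_{Nn-1}$ is the concatenation of tracks $0,\dots,N-1$. Their contents are chosen in 5.6.

Each mode is either *simple* or *copying*. Consider the $Nn$ slots in the second quarter of mode $i$. In a simple mode, the first of them is assigned track $m_i$. In a copying mode, slot $j$ is assigned track $m_i\mathsf t_j$. All other slots are assigned track $0$. In this way each block receives a symbol $\ell(t)$, and each integer $t$ receives a strip map $\gamma_t$.

We need a short formula for $\ell(t)$. Fix smooth functions with values in $[0,1]$ as follows.

- $\beta$ is supported in $(0.2,0.8)$ and equals 1 on $[0.3,0.7]$. Its 1-periodic extension is $\tilde\beta$.
- $\omega$ is 1-periodic, supported in $(0.3,0.7)$, and equals 1 on $[0.4,0.6]$.
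- $s$ is 1-periodic with values in $(0,1)$, and $s(\phi)=\phi$ on $[0.1,0.9]$.

A *comb* is a function $\sum_j\beta_{\mathsf t_j}(nu-j)$, where $\beta_1,\dots,\beta_S$ are $C^\infty$-bounded and supported in a common interval of length one. An example is $\mathsf T(u)=\sum_j\mathsf t_j\,\beta(nu-j)$. Put
$$A(\theta)=4Ns(Q\theta)-N,\qquad \mathsf d(\theta)=\mu(\theta)\,\mathsf T(A(\theta))+\mu'(\theta)\,\beta(nA(\theta)).$$
Here $\mu$ and $\mu'$ are fixed functions which vanish on the first and last tenth of each mode. The function $\mu$ equals $m_i$ on the second quarter of a copying mode $i$ and vanishes on simple modes. The function $\mu'$ is defined in the same way with the two kinds exchanged.

On the part $[0.3,0.7]$ of each slot, $\mathsf d$ is the number of the assigned track. So, with $\phi=t/nq$,
$$\ell(t)\tilde\beta(t/q)=\omega(\phi)\,\mathsf T\big(\mathsf d+s(\phi)\big)+(1-\omega(\phi))\,\mathsf T\big(s(\phi+\tfrac12)\big).\tag{1}$$
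The last term reads track $0$, which is invariant under a shift by $n/2$.

Call a function of $\theta$ *computable* if it is obtained from $C^\infty$-bounded functions by an absolutely bounded number of the following operations:

- adding two functions;
- composing on the left with a $C^\infty$-bounded function;
- composing on the left with a comb or with $\beta(n\,\cdot)$, provided the inner function $a$ is such that $na$ has bounded derivatives of all positive orders with respect to $t/q$.

Products are obtained from squares. For a fixed 1-periodic $h$ we have
$$h(n\phi)=\omega(\phi)\,h(ns(\phi))+(1-\omega(\phi))\,h(ns(\phi+\tfrac12)),$$
and $h(n\,\cdot)$ is a sum of two combs on the range of $s$. Use this with $\phi=4QN\theta$ and then with $\phi=t/nq$. It follows that $h(t/nq)$ and $h(t/q)$ are computable. Hence so is the function (1).

### 5.4. Shears

Let $\mathrm{Dil}_\lambda$ be the time-$\log\lambda$ map of a field $b_1(v)\partial_v$ supported inside $V$, with $b_1=v$ for $|v|\le v_0/3$ and $|b_1'|\le1$. For $\lambda\ge1$ it is $\lambda$-regular. Let $\mathrm{Tr}_s$ be the flow of $\partial_v$, cut off near $\partial V$.

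The terms of a comb $F$ have disjoint supports. So, for $s=O(1/n)$, the map $\exp(sF\partial_v)$ is exactly the product, for $j=0,\dots,Nn-1$, of the maps
$$\mathrm{Tr}_{-1/n}\circ\mathrm{Dil}_n^{-1}\circ\exp(sn\beta_{\mathsf t_j}\partial_v)\circ\mathrm{Dil}_n,\tag{2}$$
followed by $\mathrm{Tr}_N$. We call the product of the maps (2) a *tape factor*. The map (2) depends on $j$ only through $\mathsf t_j$.

All partial products here are $n$-regular maps of $v$. As always, a partial product may end with an incomplete flow. The flow of $\beta(nv)\partial_v$ is obtained in the same way from three simple factors.

**Lemma 5.1.** *Let $a$ be computable. There is a product $\Sigma_a$ of simple and tape factors, all preserving $\theta$, such that on any prescribed bounded range of $v$:*

*(a) $\Sigma_a(\theta,v)\approx(\theta,v+a(\theta))$;*

*(b) the partial products are 1-regular in the coordinates $(t/q,v)$, up to negligible errors.*

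*On the whole plane, the partial products and their inverses have $C^j$ norms $O(k^{c(j)})$. The number of factors is bounded and does not depend on $Q$ or $N$.*

*Proof.* We take $v_0$ large and argue by induction. A $C^\infty$-bounded function needs one simple factor. Sums correspond to compositions.

Suppose that $\Sigma_a$ has been constructed, and consider $F\circ a$. For $1\le j\le K'$, with $K'$ large, put
$$X_j=(\Sigma_a\circ\mathrm{Dil}_j)^*(jF\partial_v).$$
Near $v=0$ we have $X_j\approx F(a+jv)\partial_v$. Choose numbers $b_j$ with $\sum b_j=1$ and $\sum b_jj^i=0$ for $0<i<K'$. Then
$$\sum b_jF(a+jv)=F(a)+O(|nv|^{K'}).$$

Let $\delta=k^{-c}$ be small. Let $\Pi$ be the product of flows of the $X_j$ that Lemma 2.2 gives for $\exp(\delta\sum b_jX_j)$. Then $\Sigma_{F\circ a}=\mathrm{Dil}_\delta^{-1}\circ\Pi\circ\mathrm{Dil}_\delta$ satisfies (a).

Each flow in $\Pi$ is globally $C^1$-close to the identity, for a suitable absolute exponent in $\delta$. So the global exponents do not depend on the number of these flows.

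For (b), use the coordinate $v/\delta$. The completed flows are then flows of $F(a+j\delta v)\partial_v$ for bounded times. These fields are $C^\infty$-bounded in $(t/q,v)$, by the condition on $na$. The completed flows are followed by a partial product of $\Sigma_a$, or by $\Sigma_a$ and a partial product of the flow of $F\partial_v$. The first case is covered by induction. The second follows from $n$-regularity and the same condition on $na$. Partial products of $\Sigma_a^{-1}$ reduce to the first case, and the dilations are linear on the range concerned. ∎

### 5.5. Applying all the strip maps at once

**Lemma 5.2.** *There is a diffeomorphism $G$ supported inside $V$, with $G^{\pm1}$ of $C^j$ norm $O(k^{c(j)})$, which has the following properties up to negligible errors.*

*(a) In box coordinates at $t$, it equals $\gamma_t$ on $\{|x|<100,\ |y|\le13\}$.*

*(b) On $\{|y|\le16\}$ it moves points by $o(1)$, and is supported in the bands $|x-1000j|<100$, $|j|\le S$.*

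*(c) On $\{|y|\ge16\}$ it preserves $\theta$.*

*Proof.* Fix a smooth 1-periodic function $\mathrm{tri}$ which equals $\phi-\frac12$ on $[0.3,0.7]$, equals $-\phi$ on $[-0.2,0.2]$, and has modulus at least $0.2$ elsewhere. Fix a 1-periodic $\chi\ge0$, supported in $|\phi-\frac12|<\frac16$, with $\sum_{i=0}^3\chi(\phi+i/4)=1$. For $0\le i\le3$ put
$$\phi_i=\frac tq+\frac i4,\qquad a_i=\mathrm{tri}(\phi_i)+\frac{\ell_i\,\tilde\beta(\phi_i)}{10Sq},$$
where $\ell_0=\ell(t)$ and $\ell_1=\ell_2=\ell_3=1$. These functions are computable.

The map $G$ is a product of sixteen *layers* $\Delta^{-1}\circ\Theta\circ\Delta$, one for each $i$ and each type $(\pm,\varkappa)$. The map $\Delta$ consists of three maps applied in turn:

1. $x\mapsto x+\alpha y$, cut off between $|y|=14$ and $|y|=15$;
2. $\mathrm{Dil}_{\varkappa/wq}$;
3. $\Sigma_{a_i}$.

Let $j$ be an integer with $\chi(\phi_i(j))\ne0$. In box coordinates at $j$, for $|y|\le14$, the $v$-coordinate of $\Delta(x,y)$ satisfies
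$$u:=wq\,(v-a_i(j))\approx x\pm y .$$
The number $wq\,a_i(j)$ lies in $w\mathbb Z+1000\ell_i$. It determines $\ell_i$ and $j$ modulo $q$. Hence it determines $\gamma_j$, since for $i\ne0$ the positions concerned lie outside $W_\ell$.

We can therefore define $\Theta$ as the time-one map of a vertical field depending on $v$ alone. If $\gamma_j$ has the given type and profile $F$, this field is $\varkappa\chi(\phi_i(j))F(u)\partial_u$ for $|u|<1$. It is zero elsewhere. Its $C^m$ norms are $O(q^{2m})$, its flow is $q^2$-regular, and **it does not depend on the tape**.

On the central band, the layer is the flow of the strip field for the time $\chi(\phi_i(j))$. These times add up to 1.

While $\mathrm{tri}$ rises, the parts of $\Theta$ that belong to other symbols $\ell'$ act near $x=1000(\ell'-\ell_i)$. While it falls linearly we have $\tilde\beta=0$, so all parts act near $x=-1000\ell'$ with $\ell'\ge1$. For $|y|\le16$, "near" means within 81. Where $|\mathrm{tri}|\ge0.2$, nothing acts. This proves (a) and (b).

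Only the first map in $\Delta$ moves $\theta$, which gives (c). ∎

### 5.6. Filling the tape

Define
$$g_0=\exp(t_*X_0)\circ G\circ P,\qquad H=\exp\big(t_*\chi_0(\eta z)X_0\big)\circ G\circ P .$$
Then $H=g_0$ on $2D$. The map $H$ is a product of simple factors, tape factors, the maps $\Theta$, and the last flow. Let $Q$ be the number of these factors. It does not depend on $N$, so the definition of $N$ is legitimate.

Give the $i$-th factor mode $i$. Conjugate it by $z\mapsto\eta z$, and apply Lemma 4.2, with $\lambda=q^2$ for $\Theta$ and $\lambda=1$ otherwise.

- If it is not a tape factor, the mode is simple. We write its word in track $m_i$.
- If it is a tape factor, the mode is copying. For $1\le\ell\le S$, we write in track $m_i\ell$ the word for the map (2) with $\mathsf t_j=\ell$.

These track numbers are distinct. Unused tracks are copies of track $0$. The lengths of the words are bounded by a power of $q$ that depends only on $J'$, so they fit, by the choice of $n$.

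None of the maps written on the tracks depends on the contents of the tape. So the definition is not circular. The slots of mode $i$ compose to the $i$-th factor of $H$. By Lemma 2.1,
$$\gamma_{k-1}\circ\dots\circ\gamma_0\approx\eta H\eta^{-1}.$$

Let $\Phi(z)$ be the point of box $0$ with coordinates $\eta z$, and define
$$\mathcal Rg=\Phi^{-1}\circ g^k\circ\Phi .$$
Together with the definition of $P$, this proves the following.

**Proposition 5.3.** *We have $\mathcal Rg_0\approx g_0$ on $2D$. In box coordinates at $0$, on $\{|x|\le270,\ |y|\le12\}\setminus\Phi(D)$, we have $g_0^k\approx e^{-t_*}\mathrm{id}$. Along these orbits all derivatives up to order $r+3$ are moderate.*

## 6. Renormalization is a contraction

The orbit of $\Phi(2D)$ stays in the boxes. So $\mathcal Rg$ depends only on the restriction of $g$ to them. There write $g=g_0\circ(\mathrm{id}+e)$, with $e=(e_t)$ in box coordinates, and put
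$$\|e\|_j=\max_t\,\max_{i\le j}\,\varepsilon^i\sup_{\mathbb B}|D^ie_t| .$$
The linearization of $\mathcal R$ at $g_0$ is
$$\mathcal Le=\sum_{t=0}^{k-1}\Phi_t^*e_t,\qquad \Phi_t=g_0^t\circ\Phi,$$
restricted again to the boxes. Call a field $g_0^*\zeta-\zeta$ *trivial* if $\zeta$ is smooth, with moderate $C^{r+3}$ norm.

**Proposition 6.1.** *If $\|e\|_r\le1$, then $\mathcal L^3e=g_0^*\zeta-\zeta+O(1/k)$ in $\|\cdot\|_r$. The first term is trivial, and $\zeta$ depends linearly on $e$.*

*Proof.* By Sections 3 and 4, $\Phi_t\approx\nu_t\circ\eta\Psi_t$. Here $\nu_t$ is a composition of prefixes of an outer word, an inner word and a strip word. On the disc of radius $\varepsilon$ it satisfies $D^j\nu_t=O(\varepsilon^{1-j})$ and $(D\nu_t)^{-1}=O(1)$. The map $\Psi_t$ is a partial product of $H$, followed by a map $\Xi$ from Lemma 4.2.

We examine $\Psi_t$ on box $j$, as $j$ varies. Let $\pi$ be a polynomial field with bounded coefficients. Up to negligible errors, the restriction of $\Psi_t^*\pi$ to the boxes is a sum of fields of three kinds.

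**(I)** On box $j$ the field is $E_b(j,z)$, where $b$ records the inner letter at time $j$ and the position in its strip word. Each $E_b(t',z)$ is smooth in $t'\in\mathbb R/k\mathbb Z$, with
$$\partial_{t'}^iD_z^mE_b=O\big(k^c(Z^c/q)^iZ^{cm}\big).$$

**(II)** On box $j$ the field is $E_{\ell,h}(j,z)$, where $\ell=\ell(j)$ and $h=j\bmod q$, with
$$\partial_{t'}^iD_z^mE_{\ell,h}=O\big(k^c(q^c/k)^iq^{cm}\big).$$

**(III)** The field has norm $O(k^c)$ and vanishes unless $|j|\le q$.

To see this, note that the completed layers act on box $j$ as the flow of the strip field of $\gamma_j$, for a time which is a fixed smooth function of $j/q$. We distinguish where the partial product ends.

If it ends in a map $\Delta^{\pm1}$ or in the last flow, what follows the completed layers is $Z^c$-regular in $(t'/q,v)$. This comes from Lemmas 5.1 and 4.2; when the product ends in $\Delta^{-1}$, the current layer is counted as completed. We get kind (I).

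If it ends in $\Theta$, we use that $a_i$ near $j$ depends only on $\ell(j)$ and $j\bmod q$. The remaining dependence on $j$ is through $\theta=j/k$. The partial flow of $\Theta$ and the map $\Xi$ are $q^c$-regular. We get kind (II).

If it ends in $P$, then away from $j=0$ it is $\Xi\circ\kappa_\lambda$ with $1\le\lambda\le k$. The derivatives of order $i\ge1$ of $\kappa_\lambda$ and $\log\kappa_\lambda'$ with respect to $t'$ are $O((1+|t'|)^{-i})$. A cutoff at $|t'|\asymp q$ splits the field into kinds (I) and (III).

In all cases $\Psi_t$ is $q^c$-regular on each box. We choose the exponents in 5.1 so that $\sqrt{\rho_1}\le Z^{-c}$ and $\sqrt{\rho_1'}\le q^{-c}$ for the values of $c$ just found. In box coordinates we then have
$$\|D\Phi_t\|\le1/q,\qquad\|(D\Phi_t)^{-1}\|=O(k^c),\qquad\|\mathcal L\|=O(k^c).\tag{3}$$

Now let $e$ be arbitrary. Replace $(\nu_t\circ\eta)^*e_t$ by its Taylor polynomial $\pi_t$. Since $\eta/\varepsilon=1/q$,
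$$\mathcal Le=\sum_t\Psi_t^*\pi_t+O(k^cq^{-r}),\qquad \pi_t=O(k^c).$$
So $\mathcal Le$ is a sum of fields of the three kinds and a small remainder. We apply $\mathcal L$ to each kind.

*Kind (I).* Summing over each strip word gives errors for the inner letters. After division by $k^c$, they satisfy the hypothesis of Proposition 3.4 with $T=\sqrt q$, one strip word being the unit of time. The terms in $\xi$ telescope around the circle, and $\xi$ is periodic. Since $\mathcal Rg_0\approx g_0$, the image under $\mathcal L$ is trivial up to $O(k^cq^{-J/4})$.

*Kind (II).* Summing over each block gives errors for the symbols. Proposition 3.4 applies to the outer words with $T=n$. The image is trivial up to $O(k^cn^{-J'/2})$.

*Kind (III).* The times $|j|\le q$ lie in slots with track $0$ at the two ends of the cycle. There $\Psi_j$ is the identity or $g_0$. By Taylor expansion, the image is $\pi+g_0^*\pi'+O(k^cq^{-r})$, with $\pi,\pi'$ polynomial. This is of kind (I), up to the remainder.

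By telescoping, $\mathcal L$ sends trivial fields to trivial fields, up to negligible errors. Hence $\mathcal L^3e$ is trivial up to
$$O\big(k^c(n^{-J'/2}+q^{-J/4}+q^{-r})\big).$$
The exponent $c$ is absolute and $k\le n^3$. The order of the choices in 5.1 makes this $O(1/k)$. All the operations were linear in $e$. ∎

Define
$$\mathcal Sg=(\mathrm{id}+\zeta)^{-1}\circ\mathcal R^3g\circ(\mathrm{id}+\zeta),\qquad \zeta=\zeta(e),$$
and write $\mathcal Sg=g_0\circ(\mathrm{id}+\mathcal Ne)$ on the boxes.

**Proposition 6.2.** *There is a $C^{r+2}$ neighborhood $\mathcal B$ of $0$ which $\mathcal N$ maps into its interior, and on which $\mathcal N$ contracts a $C^{r+1}$ norm. Its radius can be taken smaller than any given power of $1/k$, by increasing $K$.*

*Proof.* There is a moderate $\Gamma\ge k$ with the following property. Let $\delta\le\Gamma^{-3}$ be a power of $1/k$, and let $K$ be so large that negligible quantities are below $\delta^3$. If $\|e\|_{r+2},\|e'\|_{r+2}\le\delta$ and $d=e-e'$, then
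$$\begin{aligned}
\|\mathcal Ne-\mathcal Ne'\|_r&\le\tfrac14\|d\|_r+\Gamma\delta\|d\|_{r+1},\\
\|\mathcal Ne-\mathcal Ne'\|_{r+1}&\le\tfrac14\|d\|_{r+1}+\Gamma\|d\|_r,\\
\|\mathcal Ne\|_{r+2}&\le\tfrac14\|e\|_{r+2}+\Gamma\|e\|_{r+1}+\delta^3.
\end{aligned}$$

Indeed, the derivative of $\mathcal R$ at $g$ is given by the formula for $\mathcal L$, with $g^t\circ\Phi$ in place of $\Phi_t$. By Lemma 2.1 these maps differ from $\Phi_t$ by a moderate multiple of $\delta$ in $C^{r+2}$. The conjugation removes the trivial term. So the first inequality follows from Proposition 6.1.

For the other two, apply the chain rule. By (3), the terms that contain the highest derivative of $d$, or of $e$, have total coefficient $O(k^cq^{-r})$. All other terms are bounded by a moderate multiple of the next lower norm, apart from the negligible term $\mathcal N0$.

Put $\|d\|_*=\|d\|_r+\|d\|_{r+1}/4\Gamma$. The first two inequalities show that $\mathcal N$ contracts this norm by $1/2$. With the third, it maps
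$$\mathcal B=\{\|e\|_{r+2}\le\delta,\ \|e\|_*\le\delta/16\Gamma^2\}$$
into its interior. ∎

Thus the iterates $\mathcal S^jg$, for $e\in\mathcal B$, converge to a fixed point $g_*$ of class $C^{r+1}$. By Lemma 2.1 they converge in $C^1$ on a neighborhood of $D$. We take $\delta$ so small that all these renormalizations are $C^1$-close to $g_0$ on $D$, even after multiplication by the moderate constants used below.

## 7. Proof of Theorem A

**Lemma 7.1.** *Let $g$ be as close to $g_0$ on $D$ as just specified. Denote the continuations of the zeros of $X_0$ by the same letters.*

*(a) $g$ has a hyperbolic saddle $\sigma_3$ of period $k$ in $V$. Every orbit in $V$ converges to the orbit of $\sigma_3$ or enters $\Phi(D)$. The stable manifold of this orbit is transverse to $W^u(\sigma_2)$, and the orbit has no homoclinic points.*

*(b) Let $\sigma_1'\in\Phi(D)$ correspond to the saddle $\sigma_1$ of $\mathcal Rg$. Its stable separatrix which leaves $\Phi(D)$ lies in $W^u(\mathsf u_0)$.*

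*Proof.* (a) For $g_0$, up to negligible errors, the vertical lines $t\in\frac12+\mathbb Z$ are permuted. Near their points with $v=0$, the return map is the linear saddle contained in $P$. This saddle persists.

Along these lines all derivatives are moderate for a bounded number of turns, and the derivative of $t$ with respect to $t$ is bounded below. So the stable manifold of $\sigma_3$ in $V$ is $C^1$-close to these lines. The curve $W^u(\sigma_2)$ enters $V$ almost tangent to $X_0$, and $d\theta(X_0)=1$. This gives transversality.

After one step, every orbit in $V$ has $|y|\le11$. If it is not on this stable manifold, $P$ moves it away from the lines, for good, into $|x|\le w/4$. From then on, each turn multiplies $x$ by $e^{-t_*}$. A non-central band of Lemma 5.2 can increase $|x|$ by a factor of at most $1.3$ during a turn, since an orbit cannot leave a small neighborhood of the band. So the orbit reaches the central band. By Proposition 5.3 it then enters $\Phi(D)$.

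(b) The separatrix leaves $\Phi(D)$ close to the negative $y$-axis. By Proposition 5.3, its backward orbits follow that axis until $y\le-3$.

For $-13\le y\le-3$, the cone $|x|\le|y|/10$ misses the supports of the strip maps. The inverses of $P$ and of $\exp(t_*X_0)$ preserve this cone and do not decrease $|y|$. Each turn multiplies $|y|$ by a factor greater than 2, as long as $|y|\le11$. So within three turns the orbit has $y<-11$.

The map $G^{-1}$ preserves the two sides of the strip $|y|\le13$, up to $o(1)$. The orbit therefore leaves $V$ through $v=-v_0$, and tends to $\mathsf u_0$. ∎

**The diffeomorphism.** Fix a Morse–Smale diffeomorphism of $M$, isotopic to the identity, with a sink which is $e^{-t_*}\mathrm{id}$ in a chart containing $2D$. Rotate the chart so that the negative $y$-axis lies in the unstable manifold of a source. Using a cutoff outside $D$, we can insert into this chart any of the maps considered above.

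Let $f_*$ be obtained from $g_*$. Let $f$ be obtained from the smooth map $\mathcal S^jg_0$, with $j$ large. Put $r_0=r+2$, and let $f'$ be $C^{r_0}$-close to $f$.

Let $g_m^*$ and $g_m'$, $m\ge0$, be the successive renormalizations of $f_*$ and $f'$, with the conjugation by $\mathrm{id}+\zeta$ included at every third step. The first sequence has period three. By Proposition 6.2, $\sup_m\|g_m'-g_m^*\|_{C^1}$ is as small as we please.

**The non-wandering set.** At level $m$ there are $k^m$ disjoint discs, each mapped by $f'$ into the next. They are images of $D$ under compositions of $m$ maps close to the $\Phi_t$. By (3), their diameters tend to zero. The nested intersection of their unions is a Cantor set, on which $f'$ is the $k$-adic adding machine.

By Lemma 7.1 and the phase portrait of $X_0$, the non-wandering points between two consecutive levels form finitely many hyperbolic periodic orbits. This proves assertion 2.

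**The conjugacy.** It suffices to conjugate $f_*$ to $f'$, since $f$ is one of the maps $f'$.

Let $A\subset D$ now denote the trapping disc bounded by $v=v_0$. For a map $g$ as above, let $\bar g$ be obtained by replacing the dynamics inside $A$ by a single hyperbolic sink. We do this with a fixed cutoff near $\partial A$. Let $\hat g_m$ be $g_m$, modified inside the next copy of $A$ so that its return map is $\bar g_{m+1}$, and inserted into $M$. For $m=0$ we modify $f_*$ or $f'$ itself.

By Lemma 7.1, the three maps $\hat g_m^*$ are Morse–Smale. The only heteroclinic orbits between saddles in $D$ are the transverse ones from $\sigma_2$ to $\sigma_3$. By [PS], there are homeomorphisms $h_m$, uniformly close to the identity, which conjugate $\hat g_m^*$ to $\hat g_m'$. We must glue them.

In the coordinates of level $m+1$, let $Y$ be the invariant closed disc bounded by $W^u(\sigma_1)\cup\{\mathsf s\}$. Let $h$ be the restriction of $h_m$ to it. The homeomorphism $\varphi=h^{-1}\circ h_{m+1}$ of $Y$ is close to the identity. It preserves the basin of $A$, and commutes with $g_{m+1}^*$ outside that basin.

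The orbits from $\mathsf u$ to $\mathsf s$ fill two open strips, whose orbit spaces are annuli. Choose a compact essential subannulus in each. Their preimages, with $\mathsf u$ and $\mathsf s$, separate $Y$ into an outer part, which contains $\partial Y\setminus\{\mathsf s\}$, and an inner part, which contains the basin of $A$.

We use the theorem of Edwards and Kirby [EK]: an embedding of a neighborhood of a compact set in a manifold, sufficiently close to the inclusion, can be changed on a compact part of that neighborhood so as to be the identity on the set, while staying close to the inclusion.

Apply it to the map induced by $\varphi$ on the orbit spaces. Lift the result, and replace it by the identity on the outer part. We obtain a homeomorphism $\varphi'$ of $Y$ with these properties:

- it is the identity on $\partial Y$;
- it equals $\varphi$ on the basin of $A$;
- it commutes with $g_{m+1}^*$ outside that basin.

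It is continuous at $\mathsf u$ and $\mathsf s$, because the interpolation takes place in a compact part of the orbit spaces. Only three configurations occur, so the required closeness is uniform in $m$.

Define $H_0=h_0$. To obtain $H_{m+1}$ from $H_m$, replace $h$ by $h\circ\varphi'$ on the copy of $Y$ at level $m+1$, and transport this change along its periodic orbit by $f_*$ and $f'$.

By induction, $H_m$ is a homeomorphism of $M$ which conjugates $f_*$ to $f'$ outside the basin of the copy of $A$ at level $m+1$. The maps $H_m$ and $H_{m+1}$ differ only inside the discs of level $m+1$, and the same holds for their inverses. The diameters of these discs decrease geometrically. Hence $H_m$ and $H_m^{-1}$ converge uniformly. The limit conjugates $f_*$ to $f'$, which proves assertion 1. ∎

## References

[AL] E. Andersén and L. Lempert, On the group of holomorphic automorphisms of $\mathbb C^n$, *Invent. Math.* 110 (1992).

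[B] P. Berger, Lectures on structural stability in dynamics, arXiv:1703.00092.

[CP] S. Crovisier and E. Pujals, From zero to positive entropy, arXiv:2302.05484.

[EK] R. Edwards and R. Kirby, Deformations of spaces of imbeddings, *Ann. of Math.* 93 (1971).

[Ga] P. Gács, Reliable cellular automata with self-organization, *J. Stat. Phys.* 103 (2001).

[GST] J.-M. Gambaudo, S. van Strien and C. Tresser, Hénon-like maps with strange attractors: there exist $C^\infty$ Kupka–Smale diffeomorphisms on $S^2$ with neither sinks nor sources, *Nonlinearity* 2 (1989).

[Gao] C. Gao, A proof of the $C^r$ closing lemma and stability conjecture, arXiv:2206.02974.

[GP] C. Gutierrez and B. Pires, On Peixoto's conjecture for flows on non-orientable 2-manifolds, *Proc. Amer. Math. Soc.* 133 (2005); arXiv:math/0312058.

[H] S. Hayashi, Connecting invariant manifolds and the solution of the $C^1$ stability and Ω-stability conjectures for flows, *Ann. of Math.* 145 (1997).

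[KV] K. Khodjasteh and L. Viola, Dynamically error-corrected gates for universal quantum computation, *Phys. Rev. Lett.* 102 (2009).

[KSS] O. Kozlovski, W. Shen and S. van Strien, Density of hyperbolicity in dimension one, *Ann. of Math.* 166 (2007).

[M] R. Mañé, A proof of the $C^1$ stability conjecture, *Publ. Math. IHÉS* 66 (1987).

[vN] J. von Neumann, *Theory of Self-Reproducing Automata*, University of Illinois Press, 1966.

[Pa1] J. Palis, On the $C^1$ Ω-stability conjecture, *Publ. Math. IHÉS* 66 (1987).

[Pa2] J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, *Astérisque* 261 (2000).

[PS] J. Palis and S. Smale, Structural stability theorems, *Proc. Sympos. Pure Math.* 14, Amer. Math. Soc., 1970.

[Pe] M. Peixoto, Structural stability on two-dimensional manifolds, *Topology* 1 (1962).

[PoS] L. Polterovich and M. Sodin, A growth gap for diffeomorphisms of the interval, *J. Anal. Math.* 92 (2004).

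[Pu] E. Pujals, Some simple questions related to the $C^r$ stability conjecture, *Nonlinearity* 21 (2008).

[PuS] E. Pujals and M. Sambarino, Homoclinic tangencies and hyperbolicity for surface diffeomorphisms, *Ann. of Math.* 151 (2000).

[Su] M. Suzuki, Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations, *Phys. Lett. A* 146 (1990).

[T] D. Turaev, Maps close to identity and universal maps in the Newhouse domain, *Comm. Math. Phys.* 335 (2015).
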